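# Nonlinear least-squares for exponential sums: quasi-optimality at polynomial cost from almost linearly many samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the approximation of an arbitrary vector $u\in\mathbb C^N$ by sums of $r$ complex exponentials with free exponents. This nonlinear model class satisfies the restricted isometry property with $O(r\ln(2r)\ln^2N)$ weighted random samples, and no non-adaptive method is quasi-optimal with fewer than order $r\ln^2(N/r)$ samples. From the same samples, semidefinite programming and linear algebra produce a model of order $O(r)$ whose error is at most an absolute constant times the best error of order $r$. No separation, incoherence or bound on the dynamic range is assumed, and there is no additive error term. The proof rests on two results of independent interest: an Adamyan–Arov–Krein theorem for finite Hankel and Toeplitz matrices, valid up to absolute constants, and a semidefinite relaxation of $H^2$ rational approximation with a rounding guarantee.

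## 1. Introduction, Scope, Contributions

Let $Y=\{0,\dots,N-1\}$ with $N\ge2$. We want to approximate an unknown $u:Y\to\mathbb C$ in the Euclidean norm $\|\cdot\|$ from few of its values. The approximants are exponential sums $v_k=\sum_{j=1}^rc_jz_j^k$ in which both $c_j$ and $z_j$ are free. This is Prony's problem, one of the oldest nonlinear fitting problems. The model class is
$$
\mathcal M_r:=\Big\{v\in\mathbb C^N:\ \exists\,q\in\mathbb C^{r+1}\setminus\{0\}\text{ with }\sum_{j=0}^rq_jv_{k+j}=0\text{ for }0\le k<N-r\Big\}.
$$
It is a closed cone, and perturbing $q$ shows that it is the closure of the set of $r$-term sums. It is invariant under reversal of the indices. Multiplying recurrences gives $\mathcal M_r+\mathcal M_s\subseteq\mathcal M_{r+s}$. Every Hankel matrix formed from consecutive entries of $v\in\mathcal M_r$ has rank at most $r$.

We use the framework of Eigel, Schneider and Trunschke [1]. Given a weight function $w>0$ with $\sum_kw(k)^{-1}=1$, draw $y_1,\dots,y_n$ independently with probabilities $w^{-1}$. Define
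$$
\|v\|_n^2:=\frac1n\sum_{i=1}^nw(y_i)|v_{y_i}|^2,\qquad
u_{\mathcal M}\in\operatorname*{arg\,min}_{v\in\mathcal M_r}\|u-v\|,\qquad
u_{\mathcal M,n}\in\operatorname*{arg\,min}_{v\in\mathcal M_r}\|u-v\|_n .
$$
The restricted isometry property $\operatorname{RIP}_A(\delta)$ states that $\big|\|v\|_n^2-\|v\|^2\big|\le\delta\|v\|^2$ for all $v\in A$.

For linear spaces, weighted least-squares needs almost linearly many samples and is easy to compute [2]. The nonlinear theory of [1] has neither feature. Its sample bound is the dimension times the square of a variation constant, which is at least cubic in $r$ here, and its estimator is the global minimizer of a nonconvex problem. We recover both features for exponential sums, at the price of a constant factor in the order of the computed model.

An algorithm has *polynomial cost* if it uses polynomially many arithmetic operations, comparisons, eigenvalue problems and semidefinite programs, all of polynomial size. These operations are treated as exact. The letter $C$ denotes absolute constants which may change from line to line.

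**Main result.** *There is an explicit weight function $w$, depending only on $N$, with the following property. Let $r\ge1$ and $n\ge Cr\ln(2r)\ln^2N$. For every $u\in\mathbb C^N$, with probability at least $9/10$:*

*(I) the least-squares estimator satisfies $\|u-u_{\mathcal M,n}\|\le C\|u-u_{\mathcal M}\|$;*

*(II) an algorithm of polynomial cost computes from the same samples a vector $\hat u\in\mathcal M_{270r}$ with*
$$
\|u-\hat u\|\le C\|u-u_{\mathcal M}\|.
$$

*Conversely, when $N/r$ is large, every constant-factor method with non-adaptive samples needs at least order $r\ln^2(N/r)$ of them.*

Part (II) is the principal contribution. To our knowledge it is new even when all $N$ values of $u$ are given.

### 1.1. Structure

Section 1.2 reviews earlier work. Section 2 proves (I) and (II). It first reduces the sampled problem to one with full data, and then solves the latter by combining a result on the half-line with one on finite Hankel matrices. Section 3 treats structured matrices, model reduction and continuous time. Section 4 proves the lower bound, and Section 5 discusses limitations.

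### 1.2. Related work

Guarantees for matrix pencil methods and for convex recovery of exponential sums usually require separated frequencies or incoherence [3, 4, 5]. Ostrovskii [6] obtained near-minimax denoising without such assumptions, for full data and Gaussian noise.

For arbitrary errors and real frequencies without separation, Chen, Kane, Price and Song [7] gave a constant-factor algorithm. It has an additive error $\eta\|u\|$, and its output has a number of terms polynomial in $r$ and $\ln(1/\eta)$. Up to logarithms, the sample bounds are $r^4$ in [8, 9] and $r^2$ in the Toeplitz setting of [10]. The algorithms of [7, 9] run in time polylogarithmic in the bandwidth, which ours does not.

For infinite Hankel matrices, the theorem of Adamyan, Arov and Krein (AAK) [11] says that the best low-rank approximation in operator norm can be chosen Hankel. Beylkin and Monzón [12] observed similar behaviour numerically for finite matrices. Kapralov, Lawrence, Makarov, Musco and Sheth [10] proved a Frobenius norm version for positive semidefinite Toeplitz matrices. Their approximation factor is $1+\varepsilon$, but they have an additive error and logarithmic factors in the rank. Our version covers all Toeplitz and Hankel matrices and has neither loss.

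On the half-line, our problem is $H^2$-optimal model reduction. The standard iteration seeks stationary points [13], and lower bounds on the error were studied in [14]. We are not aware of an earlier efficient method with a guarantee relative to the global optimum like that of Theorem 2.8.

Several ingredients are borrowed. The link between Hankel nuclear norms and Fourier $\ell^1$-norms goes back to Peller [15]. The treatment of a finite Toeplitz matrix through a centre and two corners follows Rochberg [16]. Lemma 2.3 is a version of the entropic descent estimate of Burstein, Iosevich and Krause [17], which refines [18]. Lemma 2.7 is frequency-weighted Hankel approximation [19], and Lemma 2.10 is the classical definitization of Pontryagin, Iohvidov and Krein [20]. The main new steps are Theorems 2.8, 2.12 and 2.14.

## 2. Main Result

We write $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms. Singular values are ordered as $\sigma_1\ge\sigma_2\ge\dots$ and padded with zeros. The Euclidean norm on an index set $I$ is $\|\cdot\|_I$.

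### 2.1. From samples to full data

Partition $Y$ into consecutive intervals $I_1,\dots,I_J$ such that $|I_1|=|I_J|=1$, adjacent lengths differ by a factor of at most two, and $J\le C\ln N$. To construct one, take the longest pattern of lengths $1,2,\dots,2^j,\dots,2,1$ that fits. The remainder is filled by repeating the largest length at most twice and each smaller power of two at most once.

**Definition 2.1 (Weight function and local Hankel matrices).** Set $w(k):=J|I_a|$ for $k\in I_a$, and write $\|v\|_{n,a}:=\|v\mathbf 1_{I_a}\|_n$. With $h=\lceil|I_a|/2\rceil$ and $k_0=\min I_a-h+1$, let
$$
H_a(v):=h^{-1/2}\,(v_{k_0+i+j})_{0\le i<h,\ 0\le j<|I_a|+h-1}.
$$

Each index in $I_a$ occurs exactly $h$ times in this matrix. The other indices occur at most $h$ times and lie in the adjacent intervals. With $I_0=I_{J+1}=\emptyset$, this gives
$$
\|H_a(v)\|_F\le\|v\|_{I_{a-1}\cup I_a\cup I_{a+1}}. \tag{1}
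$$

**Lemma 2.2.** *For all $v$ and $a$ there is $c\in\mathbb C^N$ with $\|c\|_1\le\sqrt2\,\|H_a(v)\|_*$ and*
$$
|I_a|^{1/2}v_k=\sum_{\nu=0}^{N-1}c_\nu e^{2\pi i\nu k/N}\qquad(k\in I_a).
$$

*Proof.* Write $H_a(v)=\sum_l\sigma_lx_ly_l^{\mathsf T}$ with unit vectors $x_l,y_l$. Summing along an antidiagonal gives $\sqrt h\,v_k=\sum_l\sigma_l(x_l*y_l)_{k-k_0}$. Each convolution has length at most $N$, so it is a cyclic convolution modulo $N$. By Parseval and Cauchy–Schwarz, its Fourier coefficients have $\ell^1$-norm at most one. Finally, $|I_a|\le2h$. ∎

**Lemma 2.3.** *Let $\xi_1,\dots,\xi_D$ be real functions bounded by one on a finite probability space. Let $t\ge1$ and $\delta,p\in(0,\frac12]$, and draw*
$$
n\ge C\delta^{-4}t\,\big(\ln(t/\delta)\ln(2D)+\ln(1/p)\big)
$$
*independent points $y_i$. With probability at least $1-p$, every real combination $f=\sum_jc_j\xi_j$ satisfies*
$$
\Big|\frac1n\sum_if(y_i)^2-\mathbb Ef^2\Big|\le\delta\big(\mathbb Ef^2+\|c\|_1^2/t\big).
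$$

The proof is in Appendix A.

**Theorem 2.4 (Restricted isometry).** *Let $t\ge1$, $\delta,p\in(0,\frac12]$ and*
$$
n\ge C\delta^{-4}t\ln N\,\big(\ln(t/\delta)\ln N+\ln(1/p)\big).
$$
*With probability at least $1-p$, for all $v\in\mathbb C^N$ and all $a$,*
$$
\big|\|v\|_{n,a}^2-\|v\|_{I_a}^2\big|\le\delta\big(\|v\|_{I_a}^2+\|H_a(v)\|_*^2/t\big). \tag{2}
$$
*On this event $\operatorname{RIP}_{\mathcal M_s}\big(\delta(1+3s/t)\big)$ holds for every $s$.*

*Proof.* By Chernoff's bound, with probability at least $1-p/2$ every interval receives between $(1-\delta/4)n/J$ and $(1+\delta/4)n/J$ points. Given these counts, the points in each interval are independent and uniform.

On each interval apply Lemma 2.3 to the $2N$ sines and cosines, with parameters $8t$, $\delta/4$ and $p/(2J)$. By Lemma 2.2, the real and imaginary parts of $|I_a|^{1/2}v$ each have coefficient norm at most $2\|H_a(v)\|_*$. Adding the two estimates gives (2).

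For $v\in\mathcal M_s$, the rank bound and (1) give $\sum_a\|H_a(v)\|_*^2\le3s\|v\|^2$. Summing (2) over $a$ proves the last claim. ∎

**Theorem 2.5 (Convex reconstruction).** *Assume (2) with $\delta=\frac12$ and $t=900r$. For each $a$ let $v^a\in\mathbb C^N$ minimize*
$$
\sum_{b=1}^J2^{-|a-b|}\Big(r^{-1/2}\|H_b(v)\|_*+45\,\|u-v\|_{n,b}\Big),
$$
*and put $\tilde u:=\sum_av^a\mathbf 1_{I_a}$. Then $\|\tilde u-f\|\le18\|u-f\|_n$ for every $f\in\mathcal M_r$.*

*Proof.* If $A$ has rank at most $r$, then
$$
\|A+X\|_*\ge\|A\|_*+\|X\|_*-2\sqrt{2r}\,\|X\|_F .
$$
This is the usual decomposition [21]. The compression $X_2$ of $X$ to the complements of the row and column spaces of $A$ satisfies $\|A+X_2\|_*=\|A\|_*+\|X_2\|_*$. The rest $X-X_2$ has rank at most $2r$ and Frobenius norm at most $\|X\|_F$.

Fix $a$. Put $x=v^a-f$ and $\epsilon_b=\|u-f\|_{n,b}$, and let $\sum'$ denote summation over $b$ with the weights $2^{-|a-b|}$. By (1), $\sum'\|H_b(x)\|_F\le5\sum'\|x\|_{I_b}$. Comparing the objective at $v^a$ and at $f$ therefore gives
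$$
\sum\nolimits'\big(r^{-1/2}\|H_b(x)\|_*+45\|x\|_{n,b}\big)\le15\sum\nolimits'\|x\|_{I_b}+90\sum\nolimits'\epsilon_b .
$$
By (2), $\|x\|_{I_b}\le\sqrt2\|x\|_{n,b}+\|H_b(x)\|_*/(30\sqrt r)$. So the left side is at least $30\sum'\|x\|_{I_b}$, and $\|x\|_{I_a}\le6\sum_b2^{-|a-b|}\epsilon_b$. Young's convolution inequality finishes the proof. ∎

The vector $\tilde u$ is accurate but need not have low order. The rest of this section converts it into a model of order $O(r)$.

### 2.2. Approximation on the half-line

Identify $\ell^2(\mathbb N_0)$ with the Hardy space $H^2$. Integrals and norms of functions refer to normalized measure on the unit circle. For $v\in\ell^2(\mathbb N_0)$ define
$$
(\Gamma_vp)_k:=\sum_{j\ge0}v_{k+j}p_j,\qquad \check v(z):=\sum_{k\ge0}v_kz^{-k},\qquad
\mathcal R_r:=\{v:\operatorname{rank}\Gamma_v\le r\}.
$$
Restrictions of elements of $\mathcal R_r$ to $Y$ lie in $\mathcal M_r$. Since $(\Gamma_vp)_k$ is the coefficient of $z^{-k}$ in $\check vp$, bounded analytic functions $b,p$ satisfy
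$$
\|\Gamma_vp\|\le\|\check vp\|,\qquad \Gamma_v(bp)=\Gamma_{\Gamma_vb}\,p. \tag{3}
$$

We use the following classical facts [15]. Every $g\in\mathcal R_r$ satisfies $\Gamma_gB=0$ for a Blaschke product $B$ of degree at most $r$ (Kronecker). Every nonzero trigonometric polynomial $W\ge0$ equals $|\psi|^2$ for a polynomial $\psi$ without zeros in the open disc (Fejér–Riesz). For such $\psi$, the space $\psi\,\mathbb C[z]$ is dense in $H^2$ (Beurling).

**Theorem 2.6 (AAK [11]).** *If $v$ is finitely supported and $s\ge0$, there is $g\in\mathcal R_s$ with $\|\Gamma_v-\Gamma_g\|_{\rm op}=\sigma_{s+1}(\Gamma_v)$.*

Such a $g$ can be computed at polynomial cost [22].

**Lemma 2.7.** *Let $v$ be supported in $[0,m)$, and let $\psi$ be a polynomial with $\psi(0)\ne0$. There is a unique $v'$ supported in $[0,m)$ with $\Gamma_{v'}\psi=v$. For each $s$ one can compute $g\in\mathcal R_s$ with*
$$
\|v-g\|\le\sigma_{s+1}(\Gamma_{v'})\,\|\psi\|.
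$$

*Proof.* The equations for $v'$ are triangular with diagonal $\psi(0)$. Let $g'$ be the AAK approximant of $v'$ and set $g=\Gamma_{g'}\psi$. By (3), $g\in\mathcal R_s$. Moreover, $v-g=(\Gamma_{v'}-\Gamma_{g'})\psi$. ∎

The difficulty is to find a good $\psi$ without knowing the best approximation. A convex problem does this. Let $S$ be the nilpotent shift on $\mathbb C^m$, regard $\Gamma_v$ as an $m\times m$ matrix, and put $P(X):=\sum_{j=0}^{m-1}S^jX(S^*)^j$. Consider
$$
\mu_r(v):=\min\big\{\operatorname{tr}(\Gamma_vX\Gamma_v^*):\ X\succeq0,\ P(X)\preceq I,\ \operatorname{tr}(I-P(X))\le r\big\}. \tag{4}
$$

**Theorem 2.8 (Relaxation and rounding).** *Let $v$ be supported in $[0,m)$, and let $r\ge1$ and $\theta\in(0,1)$. At polynomial cost one can compute $g\in\mathcal R_s$ with $s<r/\theta$ and*
$$
(1-\theta)\|v-g\|^2\le\mu_r(v)\le\operatorname{dist}(v,\mathcal R_r)^2 .
$$

*Proof.* Let $f\in\mathcal R_r$, and let $B$ be a Blaschke product of degree at most $r$ with $\Gamma_fB=0$. Let $b$ consist of the first $m$ Taylor coefficients of $B$. The matrix $P(bb^*)$ is the leading block of the orthogonal projection onto $BH^2$, a subspace of codimension at most $r$. Hence $bb^*$ is feasible. By (3),
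$$
\|\Gamma_vb\|=\|\Gamma_{v-f}B\|\le\|v-f\|.
$$
This proves the second inequality.

Now let $X=\sum_ib_ib_i^*$ be optimal, and put
$$
P=P(X),\qquad e_i=\Gamma_vb_i,\qquad W=\sum_i|\check e_i|^2 .
$$
Then $\int W=\mu_r(v)$. If $W=0$, then $\Gamma_vP=0$. In that case $\operatorname{rank}\Gamma_v\le\dim\ker P\le r$, and we take $g=v$.

Otherwise write $W=|\psi|^2$ by Fejér–Riesz, and let $v'$ be as in Lemma 2.7. For polynomials $p_i$, (3) and Cauchy–Schwarz give
$$
\Big\|\Gamma_{v'}\sum_ib_i\psi p_i\Big\|^2=\Big\|\sum_i\Gamma_{e_i}p_i\Big\|^2\le\int\Big|\sum_i\check e_ip_i\Big|^2\le\sum_i\|\psi p_i\|^2 .
$$
By density, the map $(h_i)\mapsto\Gamma_{v'}\sum_ib_ih_i$ is a contraction on tuples of $H^2$ functions. Its product with its adjoint is $\Gamma_{v'}P\,\Gamma_{v'}^*$, so this matrix is at most $I$.

Let $s$ be the number of eigenvalues of $P$ below $1-\theta$. The constraints in (4) give $s<r/\theta$. On the complementary spectral subspace, $\Gamma_{v'}$ has norm at most $(1-\theta)^{-1/2}$. Thus $\sigma_{s+1}(\Gamma_{v'})\le(1-\theta)^{-1/2}$, and Lemma 2.7 completes the proof. ∎

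An exponential sum on a finite grid may contain growing terms, so it need not extend to an element of $\mathcal R_r$. The next lemma repairs this when the sum is small on an intermediate interval.

**Lemma 2.9 (Cutting).** *Let $f\in\mathcal M_r$ and $3\le3\ell\le N$. Regard $v=f\mathbf 1_{[0,\ell)}$ as a sequence on $\mathbb N_0$. Then*
$$
\operatorname{dist}(v,\mathcal R_r)\le3\|f\|_{[\ell,3\ell)}.
$$

*Proof.* Put $e=f\mathbf 1_{[\ell,3\ell)}$. Let $V$ be the de la Vallée Poussin kernel, whose Fourier coefficients are one for $|j|\le\ell$ and zero for $|j|\ge2\ell$. It satisfies $\int|V|\le3$.

For a polynomial $p$, the entries of $\Gamma_vp$ with $k\ge\ell$ vanish. For $k<\ell$,
$$
(\Gamma_vp)_k=\sum_{j=0}^{2\ell-1}(f_{k+j}-e_{k+j})(V*p)_j .
$$
The block $(f_{k+j})$ has rank at most $r$, so its contribution vanishes for $p$ in a subspace of codimension at most $r$. On this subspace,
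$$
\|\Gamma_vp\|^2\le\int|\check e|^2|V*p|^2\le\int W|p|^2,\qquad W:=3\,|V|*|\check e|^2 .
$$
Here $W$ is a nonnegative trigonometric polynomial with $\int W\le9\|e\|^2$. If $W=0$, then $v\in\mathcal R_r$.

Otherwise write $W=|\psi|^2$ by Fejér–Riesz. The last estimate reads $\|\Gamma_{v'}(\psi p)\|\le\|\psi p\|$. By density, $\sigma_{r+1}(\Gamma_{v'})\le1$. Now apply Lemma 2.7. ∎

### 2.3. Finite Hankel and Toeplitz matrices

Let $\mathcal P_m$ be the polynomials of degree less than $m$, and let $\mathcal L_j=\operatorname{span}\{z^k:|k|\le j\}$. A bar denotes conjugation on the circle. A sequence $(t_k)_{|k|<m}$ defines the matrix $T(t)=(t_{i-j})_{0\le i,j<m}$ and the linear functional $t(z^k)=t_k$ on $\mathcal L_{m-1}$. Thus $T(t)$ is the matrix of the form $(p,p')\mapsto t(p\,\overline{p'})$ on $\mathcal P_m$.

**Lemma 2.10 (Definitization).** *Let $T(t)$ be Hermitian and nonsingular with $\kappa$ negative eigenvalues. One can compute a polynomial $q$ of degree $\kappa$ with $q(0)\neq0$ such that $t(|p|^2)\ge0$ for all $p\in q\mathcal P_{m-\kappa}$.*

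*Proof.* Multiplication by $z$, defined on $\mathcal P_{m-1}$, preserves the form. By Witt's extension theorem it extends to an invertible isometry $U$ of $\mathcal P_m$. Finding $Uz^{m-1}$ means solving $m-1$ independent linear equations and one real quadratic equation.

The map $U$ is multiplication by $z$ modulo a monic polynomial $Q$ of degree $m$ with $Q(0)\ne0$. Its invariant subspaces of codimension $\kappa$ are therefore the spaces $q\mathcal P_{m-\kappa}$ with $q\mid Q$ and $\deg q=\kappa$.

It remains to find an invariant nonnegative subspace whose dimension is the number of positive eigenvalues. This is possible for any isometry of a nondegenerate Hermitian form, by induction on the dimension. Choose an eigenvector $x$. If the form does not vanish at $x$, use the invariant complement $x^\perp$, and add $x$ if it is positive. If the form vanishes at $x$, use $x^\perp/\mathbb Cx$, which has one positive and one negative eigenvalue fewer, and take the preimage. ∎

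The next lemma is a factorization with norm control in which both factors keep prescribed zeros.

**Lemma 2.11 (Factorization in an ideal).** *Let $m\ge2$, and let $q$ have degree $d<m$ with $q(0)\ne0$. Let $g\in|q|^2\mathcal L_{m-1-d}$ be real on the circle, and let $|\zeta|=1$. Then $g=A\overline B$ with $A,B\in q\mathcal P_{m-d}$ and*
$$
\|A\|\,\|B\|\le4e\int|g(z)|\,\big(1+m^2|z-\zeta|^2\big).
$$

*Proof.* Write $g=|q|^2h$ and assume $h\ne0$. Since $h$ is real on the circle, its zeros off the circle occur in pairs $a,1/\bar a$. Also pair equal zeros on the circle as far as possible. Let $h_0$ be the monic polynomial with one zero from each pair.

An even number of distinct zeros on the circle remains. Assign them alternately, in cyclic order, to monic polynomials $h_1$ and $h_2$. Comparing zeros gives $h=c\,h_0h_1\overline{h_0h_2}$ for a constant $c$. For $\lambda>0$ set
$$
A=\lambda c\,qh_0h_1,\qquad B=\lambda^{-1}qh_0h_2,\qquad \phi=\lambda^2c\,h_1/h_2 .
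$$
Then $A,B\in q\mathcal P_{m-d}$, $g=A\overline B$ and $A=\phi B$.

For $\alpha,\beta$ on the circle, the argument of $(z-\alpha)/(z-\beta)$ is, up to an additive constant, $\pi$ times the harmonic measure of the arc from $\beta$ to $\alpha$. The zeros of $h_1$ and $h_2$ bound disjoint arcs. Hence $\phi$ maps the disc into a half-plane with $0$ on its boundary. The Schwarz–Pick lemma gives $|\phi'/\phi|\le2/(1-|z|^2)$. Integrating along a hyperbolic geodesic,
$$
\Big|\frac{\phi(z)}{\phi(z')}\Big|^{\pm1}\le\frac{4\,|1-\overline{z'}z|^2}{(1-|z|^2)(1-|z'|^2)} .
$$

Let $\tau=(1-1/m)^{1/2}$, and choose $\lambda$ so that $|\phi(\tau\zeta)|=1$. Put $\Omega(z)=4m^2(1-\tau\bar\zeta z)^2$. On $|z|=\tau$, both $|A|^2$ and $|B|^2$ are then at most $|AB\Omega|$. Since $A$ has degree less than $m$ and $|AB\Omega|$ is subharmonic,
$$
\|A\|^2\le\tau^{-2(m-1)}\int|A(\tau z)|^2\le e\int|(AB\Omega)(\tau z)|\le e\int|AB\Omega| .
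$$
The same holds for $B$. On the unit circle, $|AB|=|g|$ and $|\Omega|\le4(1+m^2|z-\zeta|^2)$. ∎

For $u\in\mathbb C^{2m-1}$ write $H(u)=(u_{i+j})_{0\le i,j<m}$.

**Theorem 2.12 (AAK theorem for finite matrices).** *For every $u\in\mathbb C^{2m-1}$ and $s\ge1$, one can compute at polynomial cost a vector $v\in\mathcal M_{26s}$ with*
$$
\|H(u)-H(v)\|_{\rm op}\le C\,\sigma_{s+1}(H(u)).
$$

*Proof.* If $26s\ge2m-1$, take $v=u$. So assume $s<m/13$. Put $t_k=u_{m-1+k}$. Then $T=T(t)$ is $H(u)$ with its columns reversed. Write $T=T_1+iT_2$ with Hermitian Toeplitz matrices $T_1,T_2$. Both satisfy $\sigma_{2s+1}(T_j)\le\sigma_{s+1}(T)$.

Let $\sigma>\sigma_{s+1}(T)$ be such that the four matrices $\sigma I\pm T_j$ are nonsingular. We construct $v$ with error $C\sigma$. If $\sigma_{s+1}(T)>0$, it suffices to choose $\sigma\le2\sigma_{s+1}(T)$. Otherwise, letting $\sigma\to0$ shows that $u$ lies in the closed set $\mathcal M_{26s}$, and we return $u$.

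*Step 1: an ideal on which $T$ is small.* The four matrices have at most $4s$ negative eigenvalues in total. Let $q$ be the product of their polynomials from Lemma 2.10, and let $d=\deg q\le4s$. On $q\mathcal P_{m-d}$ both Hermitian forms have norm at most $\sigma$. Hence
$$
|t(A\overline B)|\le2\sigma\|A\|\|B\|\qquad(A,B\in q\mathcal P_{m-d}). \tag{5}
$$

*Step 2: the centre.* Put $\mu=\lfloor m/2\rfloor\ge d$ and $m'=m-1-\mu$. Let $K\in\mathcal L_{m'}$ be the Fejér–Korovkin kernel, that is, the multiple of
$$
\Big|\sum_{j=0}^{m'}\sin\Big(\frac{\pi(j+1)}{m'+2}\Big)z^j\Big|^2
$$
with integral one. It satisfies $\int K|1-z|^2=2-2\cos\frac{\pi}{m'+2}\le4\pi^2/m^2$.

Let $g\in|q|^2\mathcal L_{\mu-d}$ be real on the circle. It is the average over $|\zeta|=1$ of the functions $g(z)K(\bar\zeta z)$. Apply Lemma 2.11 at $\zeta$ and then (5) to each of them. Averaging gives
$$
|t(g)|\le8e(1+4\pi^2)\,\sigma\int|g| .
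$$
Splitting into real and imaginary parts extends this to complex $g$, with twice the constant.

By Hahn–Banach there is $\varphi$ with $\|\varphi\|_\infty\le C\sigma$ and $t(g)=\int g\varphi$ on $|q|^2\mathcal L_{\mu-d}$. Put $y_k=\int z^k\varphi$, so that $\|T(y)\|_{\rm op}\le C\sigma$. On $|k|\le\mu$, the sequence $t-y$ satisfies the recurrence given by the coefficients of $|q|^2$. This recurrence has order $2d\le8s$ and nonzero extreme coefficients. The sequence therefore extends to a solution $f^0$ on all of $\mathbb Z$.

We have shown that there are a solution $f^0$ of this recurrence and a sequence $y$ with
$$
t_k=f^0_k+y_k\quad(|k|\le\mu),\qquad\|T(y)\|_{\rm op}\le C\sigma .
$$
The recurrence and these equations are linear in $(f^0,y)$. Minimizing $\|T(y)\|_{\rm op}$ subject to them is a semidefinite program, and it produces such a pair.

*Step 3: the corners.* The remainder $x=t-f^0-y$ vanishes for $|k|\le\mu$. Since $\operatorname{rank}T(f^0)\le8s$,
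$$
\sigma_{9s+1}(T(x))\le\sigma_{s+1}(T)+\|T(y)\|_{\rm op}\le C\sigma .
$$
Write $x=x^++x^-$ according to the sign of the index. Define $a_j=x^+_{m-1-j}$ for $0\le j<m'$, and $a_j=0$ for $j\ge m'$.

Consider the submatrix of $T(x)$ with rows $m-1-i$ and columns $j$, where $0\le i,j<m'$. It involves only positive indices and equals $(a_{i+j})$. Hence $\sigma_{9s+1}(\Gamma_a)\le C\sigma$.

Let $g\in\mathcal R_{9s}$ be the AAK approximant of $a$, and set $f^+_k=g_{m-1-k}$. Up to the order of its rows, $T(x^+-f^+)$ is a block of $\Gamma_a-\Gamma_g$. Its norm is thus at most $C\sigma$. Construct $f^-$ in the same way.

The sum $f^0+f^++f^-$ has order at most $8s+9s+9s$, and $\|T(t-f^0-f^+-f^-)\|_{\rm op}\le C\sigma$. Shifting the index gives $v$. ∎

**Corollary 2.13.** *For $s=2r$, the vector $v\in\mathcal M_{52r}$ of Theorem 2.12 satisfies*
$$
\|H(u)-H(v)\|_{\rm ui}\le C\min_{\operatorname{rank}A\le r}\|H(u)-A\|_{\rm ui}
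$$
*in every unitarily invariant norm $\|\cdot\|_{\rm ui}$.*

*Proof.* Let $X=H(u)-H(v)$ and $\sigma_j=\sigma_j(H(u))$. Split the first $53r$ singular values of $X$ into $53$ groups of size $r$. Each group is dominated entrywise by $C(\sigma_{r+1},\dots,\sigma_{2r})$. The remaining ones satisfy $\sigma_{53r+j}(X)\le\sigma_{r+j}$ by Weyl's inequality. The triangle inequality and the Eckart–Young–Mirsky theorem give the claim. ∎

### 2.4. Least-squares on a finite grid

The Frobenius norm of $H(u)$ gives little weight to the ends of $Y$. We correct the approximation there with Theorem 2.8.

**Theorem 2.14 (Quasi-optimal fitting).** *For every $u\in\mathbb C^N$ and $r\ge1$, one can compute at polynomial cost a vector $v\in\mathcal M_{270r}$ with*
$$
\|u-v\|\le C\operatorname{dist}(u,\mathcal M_r).
$$

*Proof.* We may assume $N>270r$. Let $f\in\mathcal M_r$ be a best approximation, and put
$$
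\varepsilon=\|u-f\|,\qquad m=\lceil N/2\rceil,\qquad\ell=\lfloor N/4\rfloor,\qquad I=[\ell,N-\ell).
$$

Apply Corollary 2.13 to the first $2m-1$ entries of $u$, and append a zero to the result if $N$ is even. This gives $v^0\in\mathcal M_{52r+1}$. Every index occurs at most $m$ times in the Hankel matrix, and every index in $I$ occurs at least $\ell$ times. Therefore
$$
\sqrt\ell\,\|u-v^0\|_I\le\|H(u-v^0)\|_F\le C\|H(u-f)\|_F\le C\sqrt m\,\varepsilon .
$$
So $\|u-v^0\|_I\le C\varepsilon$. The vector $f'=f-v^0$ lies in $\mathcal M_{r'}$ with $r'=53r+1$ and satisfies $\|f'\|_I\le C\varepsilon$.

Let $x^L=(u-v^0)\mathbf 1_{[0,\ell)}$. Since $[\ell,3\ell)\subseteq I$, Lemma 2.9 gives
$$
\operatorname{dist}(x^L,\mathcal R_{r'})\le\varepsilon+3\|f'\|_I\le C\varepsilon .
$$
Theorem 2.8 with $\theta=\frac12$ computes $g^L\in\mathcal R_{2r'}$ with $\|x^L-g^L\|\le C\varepsilon$ on the whole half-line. Reversing the indices gives a corresponding $g^R$ for $x^R=(u-v^0)\mathbf 1_{[N-\ell,N)}$.

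Set $v=v^0+g^L+g^R$ on $Y$. Its order is at most $52r+1+4r'\le270r$. Moreover,
$$
u-v=(u-v^0)\mathbf 1_I+(x^L-g^L)+(x^R-g^R),
$$
and each term has norm at most $C\varepsilon$. The construction uses only $u$ and $r$. ∎

*Proof of (I) and (II).* Apply Theorem 2.4 with $t=900r$, $\delta=\frac12$ and $p=\frac1{20}$. This gives (2) and $\operatorname{RIP}_{\mathcal M_{2r}}(\frac34)$. By Markov's inequality, $\|u-u_{\mathcal M}\|_n^2\le20\|u-u_{\mathcal M}\|^2$ with probability at least $\frac{19}{20}$. Assume both events.

As in [1], the RIP and the minimality of $u_{\mathcal M,n}$ give
$$
\|u_{\mathcal M}-u_{\mathcal M,n}\|\le2\|u_{\mathcal M}-u_{\mathcal M,n}\|_n\le4\|u-u_{\mathcal M}\|_n ,
$$
which proves (I).

For (II), compute $\tilde u$ by the $J$ semidefinite programs of Theorem 2.5. Let $\hat u$ be the output of Theorem 2.14 for $\tilde u$. Then
$$
\|\hat u-u_{\mathcal M}\|\le(1+C)\|\tilde u-u_{\mathcal M}\|\le18(1+C)\|u-u_{\mathcal M}\|_n .\qquad∎
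$$

## 3. Examples

### 3.1. Structured low-rank matrices

By Corollary 2.13, every square Hankel or Toeplitz matrix has an approximation of the same structure and rank at most $52r$ whose error is within an absolute factor of the best *unstructured* rank-$r$ error. One approximation works for all unitarily invariant norms.

It is also instructive to compare Theorem 2.4 with [1, Section 3.3]. There, low rank does not reduce the variation constant $K=\sup_{v\ne0}\max_kw(k)|v_k|^2/\|v\|^2$ at all. For low Hankel rank, Lemma 2.2 gives $K\le2rJ$, and the sample size exceeds this bound only by two logarithms.

### 3.2. Model reduction

The elements of $\mathcal R_r$ are the impulse responses of stable scalar systems of order at most $r$, and the $\ell^2$-distance is the $H^2$-error. For a finite impulse response, Theorem 2.8 gives the following guarantees relative to the best system of order $r$.

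| $\theta$ | order of the output | approximation factor |
|---|---|---|
| $r/(r+1)$ | at most $r$ | $\sqrt{r+1}$ |
| $1/2$ | at most $2r-1$ | $\sqrt2$ |
| $\varepsilon\le1/2$ | less than $r/\varepsilon$ | $1+\varepsilon$ |

The value of (4) is a computable lower bound on the optimal squared error. Infinite responses can be truncated first, at the cost of an additive error proportional to the discarded tail.

### 3.3. Continuous time

For $F\ge1$, let $\mathcal E_{r,F}$ be the closure in $L^2[0,1]$ of the sums $\sum_{j\le r}c_je^{\lambda_jy}$ with complex $|\lambda_j|\le F$. It contains the Fourier-sparse signals of [7, 8, 9]. We need a crude Markov inequality, which is proved in Appendix B.

**Lemma 3.1.** *Every $f\in\mathcal E_{r,F}$ satisfies $\|f'\|_{L^2}\le Cr^6F\|f\|_{L^2}$.*

**Corollary 3.2.** *With $n\ge Cr\ln(2r)\ln^2(2rF)$ non-adaptive random samples, weighted least-squares over $\mathcal E_{r,F}$ has error at most $C\operatorname{dist}(u,\mathcal E_{r,F})$ with probability at least $9/10$, for each $u\in L^2[0,1]$.*

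*Proof.* Take $N=\lceil Cr^6F\rceil$ with $C$ large, and shift the grid $Y/N$ by a uniform element of $[0,1/N)$. For $f\in\mathcal E_{2r,F}$, the grid average of $|f|^2$ differs from its integral by at most
$$
2N^{-1}\|f\|_{L^2}\|f'\|_{L^2}\le\tfrac12\|f\|_{L^2}^2 .
$$
The restriction of $f$ to the grid lies in $\mathcal M_{2r}$. Sample the grid as in Definition 2.1, with weights $w/N$. Theorem 2.4 gives $\|f\|_{L^2}\le C\|f\|_n$ for all such $f$, with probability at least $19/20$. The random shift makes $\|\cdot\|_n^2$ unbiased on $L^2[0,1]$, so the proof of (I) applies. ∎

## 4. Dependence on the sampling strategy

No other choice of non-adaptive points, and no other reconstruction method, can save much. The proof uses the standard Gaussian channel argument on many scales at once.

**Theorem 4.1.** *For $\Lambda\ge1$ there are $c_\Lambda,C_\Lambda>0$ such that the following holds for $N\ge C_\Lambda r$. Suppose that a randomized method reads $n$ entries at positions independent of $u$. Suppose also that, for every $u$, it returns $\hat u\in\mathbb C^N$ with $\|u-\hat u\|\le\Lambda\operatorname{dist}(u,\mathcal M_r)$ with probability at least $3/4$. Then*
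$$
n\ge c_\Lambda\,r\ln^2(N/r).
$$

*Proof.* Put $\eta=1/(24\Lambda)$, $b=\lceil6/\eta^2\rceil$, $Q=\lfloor\sqrt{N/r}\rfloor$ and $P=rQ$. The disjoint intervals $[Pb^{2j-1},Pb^{2j+1})$ lie in $Y$ for $1\le j\le J'$, where $J'\ge c_\Lambda\ln(N/r)$. Fix one of them, $B$, which receives at most $n/J'$ samples in expectation, and let $L=Pb^{2j}$ for its index $j$.

For $\omega\in\{0,\dots,Q-1\}^r$ define
$$
g_\omega(k)=r^{-1/2}\sum_{l=0}^{r-1}e^{2\pi i(lQ+\omega_l)k/P},\qquad
\chi(k)=(1-e^{-2/L})^{1/2}e^{-k/L},
$$
and $f_\omega=\chi g_\omega\in\mathcal M_r$. The sequence $\chi^2$ has total mass one on $\mathbb N_0$ and mass at most $3/b$ outside $B$. It varies by a factor of at most two over a period $P$. Orthogonality over each period gives
$$
\|f_\omega\|_{Y\setminus B}^2\le\eta^2,\qquad
\|f_\omega-f_{\omega'}\|^2\ge\frac{\#\{l:\omega_l\ne\omega'_l\}}{2r}. \tag{6}
$$

Choose $\omega$ uniformly, and let $u=\mathbf 1_B\,\chi\,(g_\omega+\eta\xi)$ with independent standard complex Gaussians $\xi_k$. Then $\mathbb E\|u-f_\omega\|^2\le2\eta^2$. With probability at least $1/2$, the method succeeds and $\|u-f_\omega\|\le3\eta$. In that case $\|\hat u-f_\omega\|\le\frac14$.

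By (6), at most $2^rQ^{r/2}$ values of $\omega$ are this close to a given $\hat u$. Fano's inequality shows that the mutual information between $\omega$ and the observations is at least $\frac r4\ln(Q/4)-\ln2$.

On the other hand, $g_\omega(k)$ has variance at most one. Each sample in $B$ therefore contributes at most $\ln(1+\eta^{-2})$, and the other samples contribute nothing. Thus
$$
\frac n{J'}\ln(1+\eta^{-2})\ge\frac r4\ln(Q/4)-\ln2 ,
$$
which proves the claim when $N/r$ is large. ∎

## 5. Discussion

For exponential sums, empirical nonlinear least-squares behaves much like its linear counterpart. One sampling density works for all orders. The sample size is optimal among non-adaptive methods up to a factor $\ln(2r)$ when, for instance, $r\le\sqrt N$. A quasi-optimal model can be computed without local search.

The results have three limitations. First, on a finite grid the computed model has order $O(r)$, and we do not know whether order exactly $r$ is attainable with a constant factor at polynomial cost. Second, the constants are far from optimized, and rounding errors have not been analysed. Third, the factorization arguments are univariate. Multivariate exponential sums are a structured class of low-rank tensors, and extending Theorem 2.14 to them is a natural next problem.

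## Appendix A. Proof of Lemma 2.3

We follow the descent method of [17]. By homogeneity it suffices to bound
$$
Z:=\sup_{f\in\mathcal F}\Big|\frac1n\sum_if(y_i)^2-\mathbb Ef^2\Big|,\qquad
\mathcal F:=\Big\{f=\sum_jc_j\xi_j:\ \|c\|_1\le\sqrt t,\ \mathbb Ef^2\le1\Big\}.
$$
We show $Z\le C\delta$ for sufficiently small $\delta$, which is enough after rescaling $\delta$. Fix the points $y_i$. Put $\tau_j=2^{-j}\sqrt t$, and let $L$ be the first index with $\tau_L^2\le\delta$.

*Descent.* List the functions $\pm\xi_j$ as $\zeta_1,\dots,\zeta_{2D}$. Write $f=\sqrt t\sum_\nu q_\nu\zeta_\nu$ with a probability vector $q$. We maintain a probability vector $\pi$, initially uniform, and the function $g=\sqrt t\sum_\nu\pi_\nu\zeta_\nu$.

In stage $j=1,\dots,L$, set $\eta_j=\delta\tau_j/\sqrt t$. As long as there are $i$ and a sign $s$ with $s(f-g)(y_i)>\delta\tau_j$, multiply each $\pi_\nu$ by $e^{\eta_js\zeta_\nu(y_i)}$ and renormalize. By Hoeffding's lemma, each update decreases $\operatorname{KL}(q\|\pi)$ by at least $\eta_j^2/2$. If stage $j$ has $k_j$ updates, then
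$$
\sum_j\tau_j^2k_j\le2\delta^{-2}t\ln(2D). \tag{7}
$$
Let $g_j$ be the function at the end of stage $j$. It satisfies $|f-g_j|\le\delta\tau_j$ at all sample points.

*Level sets.* Let $h_j(i)=g_j(y_i)^2$ if $j$ is the first stage with $|g_j(y_i)|>\tau_j$, and let $h_j(i)=0$ otherwise. In the first case, $(1-\delta)\tau_j\le|f(y_i)|\le2(1+\delta)\tau_j$. If no such stage exists, then $f(y_i)^2\le2\delta$. Consequently,
$$
0\le h_j\le9\tau_j^2,\qquad\Big|f(y_i)^2-\sum_jh_j(i)\Big|\le C\delta f(y_i)^2+2\delta . \tag{8}
$$

*Counting.* The vector $h_j$ is determined by the array $R_j\in\mathbb N_0^{2nj}$ that counts the updates of each type $(i,s)$ in each stage up to $j$. Its entries sum to $|R_j|=k_1+\dots+k_j$. With $x=\delta^2/(Lt)$, summation over all arrays gives
$$
\sum_Rx^{|R|}=(1-x)^{-2nj}\le e^{4nLx}.
$$

Let $\epsilon_i$ be independent random signs, and put $\lambda_j=2\delta/(9\tau_j^2)$. For a fixed vector $0\le h\le9\tau_j^2$ we have $\mathbb E\exp\big(\lambda_j\sum_i(\epsilon_i-\delta)h(i)\big)\le1$. Sum this over the arrays that occur, with weights $x^{|R|}$, and apply Jensen's inequality:
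$$
\mathbb E_\epsilon\sup_{f\in\mathcal F}\Big[\sum_i(\epsilon_i-\delta)h_j(i)-\frac{|R_j|\ln(1/x)}{\lambda_j}\Big]\le\frac{4nLx}{\lambda_j}.
$$
The right sides sum over $j$ to at most $6\delta n$. Moreover, $\sum_j\tau_j^2|R_j|\le\frac43\sum_j\tau_j^2k_j$. Together with (7) and (8), this yields
$$
\mathbb E_\epsilon\sup_{f\in\mathcal F}\sum_i\epsilon_if(y_i)^2\le C\delta n(1+Z)+C\delta^{-3}t\ln(2D)\ln(t/\delta).
$$

*Conclusion.* Since $0\in\mathcal F$, symmetrization bounds $\mathbb EZ$ by $4/n$ times the expectation of the left side. The hypothesis on $n$ gives $\mathbb EZ\le C\delta(1+\mathbb EZ)$, and hence $\mathbb EZ\le C\delta$.

The functions $f^2$ take values in $[0,t]$ and have variance at most $t$. Talagrand's inequality in the form of [23] gives, with probability at least $1-p$,
$$
Z\le2\,\mathbb EZ+C\sqrt{t\ln(1/p)/n}+Ct\ln(1/p)/n\le C\delta .\qquad∎
$$

## Appendix B. Proof of Lemma 3.1

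By density it suffices to treat sums with distinct exponents. We first bound the endpoint values with an annihilating polynomial, in the spirit of [7].

Assume for the moment that all $\operatorname{Re}\lambda_j\ge0$. With $\gamma=1-1/r$, let $\pi(z)=(1-z)\sum_{l=0}^{r^2-1}(\gamma z)^l$. On the closed disc,
$$
|\pi|\le\frac{2(1+\gamma^{r^2})}{1+\gamma}\le(1+1/r)^2 .
$$
For $h>0$, the polynomial $P(z)=\prod_j\pi(ze^{-\lambda_jh})$ has degree at most $r^3$ and is bounded by $e^2$ on the disc. It satisfies $P(0)=1$ and vanishes at every $e^{\lambda_jh}$. Hence $\sum_lP_lf(lh)=0$, and
$$
|f(0)|^2\le e^4\sum_{l=1}^{r^3}|f(lh)|^2 .
$$
Averaging over $0<h<1/(Fr^3)$ gives $|f(0)|^2\le e^4r^6F\int_0^{1/F}|f|^2$.

For general exponents, apply this to $e^{Fy}f(y)$ and to $e^{Fy}f(1-y)$. It follows that $|f(0)|^2$ and $|f(1)|^2$ are at most $e^6r^6F\|f\|_{L^2}^2$.

Let $D$ be differentiation on the span of the exponentials. The quadratic form of $D+D^*$ is $|f(1)|^2-|f(0)|^2$, so $\|D+D^*\|_F\le2e^6r^6F$. In an orthonormal Schur basis, $D$ is upper triangular with diagonal entries $\lambda_j$, and its strictly upper part equals that of $D+D^*$. Therefore $\|D\|_{\rm op}\le F+2e^6r^6F$. ∎
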